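\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{{\mathbf H}^3}
\newcommand{\K}{\mathcal K}
\newcommand{\T}{\mathcal T}
\newcommand{\G}{\mathcal G}
\newcommand{\V}{\mathcal V}
\newcommand{\bd}{\partial}
\newcommand{\sm}{\setminus}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pos}{\mathrm{pos}}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\psl}{\mathrm{PSL}(2,\mathbb C)}

\title{Path components of deformation spaces\\ of Kleinian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

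\begin{abstract}
We determine the path components of the space $AH(M)$ of marked hyperbolic $3$-manifolds homotopy equivalent to a compact $3$-manifold $M$, whose boundary may be compressible. Two points are joined by a path if and only if their marked homeomorphism types differ by finitely many shuffles along primitive solid tori. In particular, every component of $AH(M)$ is path connected when $\bd M$ is incompressible. This fails in general: we give an example in which the closure of one component of the interior of $AH(M)$ meets infinitely many path components.
\end{abstract}

\section{Introduction}

The ending lamination theorem classifies the points of a deformation space of Kleinian groups. Its invariants vary discontinuously, so it does not tell us which groups can be deformed continuously into one another. In this paper we answer that question for all finitely generated, torsion-free, non-elementary Kleinian groups.

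Let $M$ be a compact hyperbolizable $3$-manifold, and let $AH(M)$ be the space of conjugacy classes of discrete faithful representations $\pi_1(M)\to\psl$. Each $\rho\in AH(M)$ has a marked homeomorphism type $\Theta(\rho)$, that of a compact core of its quotient manifold. These types enumerate the components of the interior of $AH(M)$. Anderson and Canary \cite{AC} discovered that two such components can {\it bump}, that is, have intersecting closures. When $\bd M$ is incompressible, Anderson, Canary and McCullough \cite{ACM} proved that this happens exactly when the two types differ by a primitive shuffle. With the density theorem \cite{NS,Oh}, their result enumerates the connected components of $AH(M)$ in that case. See \cite{Ca3} for a survey.

The bumping theorem and the density theorem produce convergent sequences. One cannot in general interpolate a path through such a sequence, since Bromberg \cite{Br} and Magid \cite{Mag} showed that deformation spaces need not be locally connected. Ito \cite{It} found the same failure in a linear slice of the space of punctured torus groups. Local connectivity does hold at many points when $\bd M$ is incompressible \cite{BBCM}. As far as we know, however, the path components have not been determined even in that case. (Paths in the Chabauty topology, along which the group may change, are studied in \cite{Ze}.)

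A {\it shuffle} is the following operation. Take a solid torus in $M$ which meets $\bd M$ in longitudinal annuli and whose core generates a maximal abelian subgroup. Cut it out, and glue it back with the annuli of its frontier in another cyclic order. The precise definition is in Section 2.

\begin{thm}\label{main}
Let $M$ be a compact hyperbolizable $3$-manifold with non-abelian fundamental group. Two points $\rho,\rho'\in AH(M)$ are joined by a path in $AH(M)$ if and only if $\Theta(\rho)$ and $\Theta(\rho')$ are related by a finite sequence of shuffles.
\end{thm}

Theorem \ref{full} adds an explicit complete set of invariants for this relation.

\begin{cor}\label{cor}
\begin{enumerate}
\item If $\bd M$ is incompressible, every component of $AH(M)$ is path connected.
\item If $\pi_1(M)$ is a free product of closed hyperbolic surface groups and infinite cyclic groups, then $AH(M)$ is path connected.
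\end{enumerate}
\end{cor}

The hypothesis in the first statement cannot be dropped.

\begin{thm}\label{example}
There is a compact hyperbolizable $3$-manifold $M$ with
$$\pi_1(M)=\la u,v,w : u^3v^3w^2=1\ra*\Z,$$
and a component of the interior of $AH(M)$ whose closure meets infinitely many path components of $AH(M)$. In particular, $AH(M)$ has a connected component which is not path connected.
\end{thm}

Here is the picture behind these results. Suppose that $\rho_n\to\rho$, that $\rho(b)$ is $z\mapsto z+1$, and that the complex lengths $\lambda_n$ of $\rho_n(b)$ tend to $0$ tangentially, so that $\im(2\pi i/\lambda_n)$ is bounded. Along a subsequence, $2\pi i/\lambda_n$ converges modulo $\Z$ to some $\zeta$, and the geometric limit contains $z\mapsto z+\zeta$. This is the parameter which governs the limits of linear slices in \cite{It}. The homeomorphism type can jump when the limit set $\Lambda$ of $\rho$ is interleaved with $\Lambda+\zeta$.

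Along a path, $2\pi i/\lambda_t$ runs continuously to infinity, so its real part takes every value modulo $\Z$. Thus $\Lambda+\zeta$ has to slide through a full period without crossing $\Lambda$. Primitive annuli provide horizontal gaps in which it can slide, and we use these to realize every shuffle by a path. For the converse we express the change of type as a sum over the copies of a compact core which appear in a geometric limit. We then show that, along a path, each new copy contributes zero modulo shuffles. No classification of geometric limits is needed.

Our construction of paths combines the wrapping construction of \cite{AC,ACM} with Bromberg's idea \cite{Br} of varying the cusp parameter $\zeta$ before filling. The use of limit set intersection theorems in geometric limits follows \cite{ACM}.

Section 2 fixes notation. In Section 3 we define the invariants, and show that they determine the marked homeomorphism type up to shuffles. Paths are constructed in Section 4. In Section 5 we prove that the invariants are constant along paths, and in Section 6 we deduce the results above. The proof of Theorem \ref{main} is the following cycle:
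$$
\fbox{path}\overset{\text{Thm.\ \ref{constant}}}{\Longrightarrow}
\fbox{same invariants}\overset{\text{Prop.\ \ref{complete}}}{\Longrightarrow}
\fbox{shuffles}\overset{\text{Thms.\ \ref{shufflepath}, \ref{fibre}}}{\Longrightarrow}
\fbox{path}
$$

\section{Spaces of representations}

\subsection{Marked homeomorphism types}

All $3$-manifolds are oriented, and $G=\pi_1(M)$ is non-abelian. We assume that $\bd M$ has a component of genus at least two. (Otherwise $AH(M)$ consists of two points of different types, and there is nothing to prove.) The space $AH(M)$ is locally compact and metrizable, and paths in it lift to paths of representations. We write $N_\rho=\HH/\rho(G)$. All hyperbolic $3$-manifolds with finitely generated fundamental group are tame \cite{Ag,CG}.

A {\it marked manifold} is a compact hyperbolizable manifold $M'$ with an isomorphism $G\to\pi_1(M')$, taken up to conjugation and orientation-preserving homeomorphism. A compact core of $N_\rho$ defines the marked manifold $\Theta(\rho)$. Let $MP(M')$ be the set of geometrically finite $\rho$ without rank-one cusps such that $\Theta(\rho)=M'$. These sets are non-empty, and they are the components of the interior of $AH(M)$. The Ahlfors--Bers map is a continuous surjection onto $MP(M')$ from the Teichm\"uller space of the non-toral part of $\bd M'$. There is a similar map for geometrically finite representations with a given parabolic locus. See \cite{CM} for these facts.

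We will use the following consequence of the Margulis lemma.

\begin{lem}\label{margulis}
For each $D$ there is $\epsilon>0$ with the following property. If a torsion-free Kleinian group has two non-commuting elements which move $o\in\HH$ by at most $D$, then all its non-trivial elements move $o$ by at least $\epsilon$.
\end{lem}

\subsection{Shuffles}

A properly embedded annulus in a marked manifold $M_1$ is {\it primitive} if its core generates a maximal abelian subgroup. A solid torus $V\subset M_1$ is {\it primitive} if its core generates a maximal abelian subgroup and $V\cap\bd M_1$ is a non-empty union of disjoint annuli, each homotopy equivalent to $V$ by inclusion. Let $X$ be the closure of $M_1\sm V$. Then $X\cap V$ consists of primitive annuli $A_1,\dots,A_q$.

\begin{defn}
A marking-preserving homotopy equivalence $\psi:M_1\to M_2$ is a {\it shuffle} along $V$ if there is a primitive solid torus $V'\subset M_2$ such that $\psi^{-1}(V')=V$, and $\psi$ maps $X$ by an orientation-preserving homeomorphism onto the closure of $M_2\sm V'$.
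\end{defn}

Thus $M_2$ is obtained by gluing a solid torus to $X$ along $A_1,\dots,A_q$ in some cyclic order. Every order can occur. The order determines the marked manifold $M_2$, because two maps $V\to V'$ which are the identity on the $A_j$ differ, up to homotopy relative to the $A_j$, by Dehn twists along these annuli.

Let $N$ be hyperbolizable with incompressible boundary. Its characteristic submanifold $\Sigma(N)$ is a disjoint union of $I$-bundles, solid tori and thickened tori. Every essential singular annulus is properly homotopic into $\Sigma(N)$, and every embedded one is isotopic into it; see \cite{CM}. A {\it primitive shuffle} $N\to N'$ in the sense of \cite{ACM} is a simultaneous shuffle along primitive solid tori which are components of $\Sigma(N)$, and whose images are components of $\Sigma(N')$. Being related by a primitive shuffle is an equivalence relation \cite[Section 7]{ACM}.

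\begin{thm}[Anderson--Canary--McCullough {\cite[Theorem A]{ACM}}]\label{acm}
If $N$ has non-empty incompressible boundary, the primitive shuffle class of $\Theta(\rho)$ is locally constant on $AH(N)$.
\end{thm}

\section{Chambers and positions}

\subsection{Chambers}

Let $N$ be hyperbolizable with non-empty incompressible boundary and non-abelian fundamental group $H$. Let $Y$ be its universal cover. We call the components of $\bd Y$ {\it planes}, and call a plane {\it toral} if it covers a torus.

\begin{defn}
Two planes are {\it adjacent} if they are joined by a lift of a primitive annulus. The classes of the equivalence relation generated by adjacency are the {\it chambers} of $N$. They form an $H$-set $\K(N)$.
\end{defn}

A toral plane is a chamber by itself. Let $W$ be the union of $\bd N$ and those components of $\Sigma(N)$ which contain an essential primitive annulus. Such a component is an $I$-bundle or a primitive solid torus, and any two planes meeting the same lift of it are adjacent. So chambers correspond to the components of the preimage of $W$ in $Y$.

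\begin{lem}\label{invariant}
At most one chamber is fixed by $H$.
\end{lem}

\begin{proof}
Suppose that $K\ne K'$ are both fixed. If $K'$ had more than one plane, its component in the preimage of $W$ would contain a lift of an essential annulus. The component of $K$ is connected, is $H$-invariant, and misses all lifts of this annulus. This is impossible, since an essential annulus defines a non-trivial splitting of $H$. Hence $K'$ is a single plane, and $H$ is the fundamental group of a component of $\bd N$. Then $N$ is the product of a surface and an interval, and has only one chamber.
\end{proof}

Poincar\'e duality gives a homomorphism
$$
\bd_N:H^2_c(Y)\cong H_1(Y,\bd Y)\to H_0(\bd Y)\to\Z[\K(N)],
$$
whose image consists of the elements with coefficient sum zero.

\begin{lem}\label{chambers}
Let $\psi:N\to N'$ be a primitive shuffle, with $H$-equivariant lift $\tilde\psi:Y\to Y'$. There is a unique bijection $\K(N)\cong\K(N')$ under which $\bd_N\circ\tilde\psi^*=\bd_{N'}$. It is equivariant, and depends only on the marked manifolds $N$ and $N'$.
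\end{lem}

\begin{proof}
Let $\V$ and $\V'$ be the unions of the shuffled solid tori, and identify the closures of their complements with $X$. A {\it face} is a component of the preimage of $X\cap\bd N$. Each plane is a union of faces and of strips lying over $\V$. Each essential primitive annulus is isotopic into $X$ or into $\V$. Therefore chambers correspond to the classes of faces under the equivalence relation generated by two conditions: meeting the same lift of a component of $\V$, and being joined by a lift of a primitive annulus contained in $X$. This description is the same for $N'$, and gives an equivariant bijection.

The group $H_1(Y',\bd Y')$ is generated by arcs which end on faces and miss the lifts of $\V'$. Indeed, a subarc crossing a lift of a solid torus can be pushed to the boundary of that lift. We then delete its parts in $\bd Y'$ and push the rest off the lift. Over the resulting arcs $\tilde\psi$ is an orientation-preserving homeomorphism, so $\bd_N\circ\tilde\psi^*=\bd_{N'}$.

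This identity determines the image of each difference $K-K'$, and hence determines the bijection. Finally, $\tilde\psi^*$ depends only on the markings, since any two equivariant maps $Y\to Y'$ are equivariantly, hence properly, homotopic.
\end{proof}

From now on we identify the chambers of all manifolds in one primitive shuffle class.

\subsection{Positions}

Write $G=G_1*\cdots*G_k*F$, where $F$ is free and the $G_i$ are freely indecomposable and not cyclic. A {\it factor} is a conjugate of some $G_i$. Non-trivial elements of distinct factors do not commute.

A marked manifold $M'$ is obtained by attaching $1$-handles to a union of balls and of {\it pieces} $N_1,\dots,N_k$, where $N_i$ has incompressible boundary and fundamental group $G_i$. If $G_i$ is non-abelian, the handles are attached to non-toral components of $\bd N_i$, and $N_i=\Theta(\rho|G_i)$ whenever $\Theta(\rho)=M'$. If $G_i\cong\Z^2$, then $N_i$ is a thickened torus with handles on one side only. We regard that side as part of the data of $N_i$. There are then two possible marked pieces, distinguished by the orientation which $\C$ induces on the lattice $\rho(G_i)$.

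We say that two marked manifolds have {\it equivalent pieces} if their abelian pieces agree and their non-abelian pieces differ by primitive shuffles.

The lifts of the pieces and balls are the vertices of a $G$-tree $\T$, whose edges are the lifts of the handles. The action is cocompact, the edge stabilizers are trivial, and the non-trivial vertex stabilizers are the factors. Let $v_H$ be the vertex fixed by a non-abelian factor $H$, and let $Y_H$ be the corresponding lift of a piece. We {\it label} each edge at $v_H$ by the plane of $Y_H$ which contains the foot of its handle.

Conversely, the marked pieces, such a tree, and an equivariant labelling by non-toral planes determine a marked manifold. The choice of the feet within their planes does not matter, since any two choices are related by an isotopy of the feet in $\bigcup\bd N_i$.

\begin{defn}
Let $H\ne H'$ be non-abelian factors. The {\it position} $\pos(H,H')$ is the chamber of $Y_H$ containing the label of the first edge of the segment from $v_H$ to $v_{H'}$.
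\end{defn}

Note that
\begin{equation}\label{equiv}
\pos(H,hH'h^{-1})=h\cdot\pos(H,H')\qquad(h\in H).
\end{equation}
In Section 5.2 we will read positions off from limit sets. This shows that they depend only on the marked manifold, and not on the handle decomposition.

\begin{prop}\label{complete}
Two marked manifolds with equivalent pieces and the same positions are related by a finite sequence of shuffles.
\end{prop}

\begin{proof}
{\it Step 1.} Move the feet off the solid tori which are to be shuffled in the pieces. A primitive shuffle of a piece then extends to a finite sequence of shuffles of the whole manifold. Each foot stays on its face, so positions are unchanged. We may thus assume that the two manifolds have the same marked pieces.

\medskip
{\it Step 2.} Replacing the label of one orbit of feet by an adjacent plane is a shuffle. To see this, let $V_0$ be a regular neighborhood, in the piece, of the primitive annulus concerned. It meets the boundary of the piece in two annuli $B$ and $B'$. Move the foot within its plane to the relevant lift of $B$, and move all other feet off $V_0$. Remove from $V_0$ a thin collar of a smaller annulus in $B$ which contains the foot. What remains is a primitive solid torus with three frontier annuli. Changing their cyclic order transfers the collar, with the foot, from $B$ to $B'$.

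Hence the manifold is determined up to shuffles by the tree $\T$ labelled by chambers.

\medskip
{\it Step 3.} An {\it elementary collapse} contracts an orbit of edges whose endpoints lie in different orbits, one of them with trivial stabilizer. An {\it expansion} is the inverse operation. We recall that two cocompact $L$-trees $\T_1,\T_2$ for a torsion-free group $L$, with trivial edge stabilizers and the same non-trivial vertex stabilizers, are related by finitely many of these moves; compare \cite{GL}.

The proof is Stallings' folding argument. Take an equivariant map $\T_1\to\T_2$, and subdivide $\T_1$ to make it simplicial. One orbit at a time, contract edges mapped to points and fold adjacent edges with the same image. Each step lowers the number of edge orbits. It creates no new vertex group or edge group, since the resulting tree maps to $\T_2$. So the two vertices being identified lie in different orbits, and one has trivial stabilizer. In particular each fold is an expansion followed by two elementary collapses. We end with an invariant subtree of $\T_2$, onto which $\T_2$ collapses.

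\medskip
{\it Step 4.} For each non-abelian factor $H$ and each non-toral chamber $K$ of $Y_H$, add to $\T$ a new vertex $(H,K)$, joined to $v_H$ by a new edge. Reattach to $(H,K)$ the edges at $v_H$ with label $K$. Now delete the vertices $v_H$ and the new edges. This leaves a forest with trivial edge stabilizers. Distinct vertices $(H,K)$ and $(H',K')$ lie in the same component of the forest if and only if $H\ne H'$ and
$$
\pos(H,H')=K,\qquad\pos(H',H)=K',\qquad\pos(H'',H)=\pos(H'',H')
$$
for every other non-abelian factor $H''$. Every component contains a new vertex, unless there is no non-abelian factor, in which case the forest is $\T$ itself.

Consequently the forests of our two manifolds have the same $G$-set of components. Corresponding components have the same stabilizer $L$ and contain the same new vertices. Both are cocompact $L$-trees. Their non-trivial vertex groups are the stabilizers of these new vertices and the abelian factors contained in $L$. By Step 3 they are related by elementary collapses and expansions. We perform these moves $G$-equivariantly on each of the finitely many orbits of components.

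In the manifold, an elementary collapse absorbs a ball and a handle into the neighboring ball or piece. The other feet on the ball then lie on the plane which carried the absorbed handle. This does not change the marked manifold. By Step 2, the proposition follows.
\end{proof}

\section{Construction of paths}

\subsection{Filling along a path}

Suppose that a rank-two cusp group is generated by $b:z\mapsto z+1$ and $c:z\mapsto z+\zeta$. The {\it normalized length} of $c$ is $|\zeta|/\sqrt{|\im\zeta|}$. We use the filling theorem which comes from the work of Hodgson--Kerckhoff, Bromberg and Brock--Bromberg; see \cite[Theorem 2.5]{Br} and, for several cusps, \cite[Section 4]{Mag}.

\begin{thm}\label{filling}
Given an integer $r$, a number $J>1$ and a small $\epsilon>0$, there is $L>0$ with the following property. Let $\hat N$ be a geometrically finite hyperbolic $3$-manifold without rank-one cusps, and let $c_1,\dots,c_r$ be slopes of normalized length at least $L$ on distinct cusps. Then the Dehn filling of $\hat N$ along these slopes has a geometrically finite structure with the same conformal boundary. The inclusion of $\hat N$ in it can be chosen $J$-bi-Lipschitz outside the $\epsilon$-thin parts of these cusps.
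\end{thm}

\begin{prop}\label{fillpath}
Let $M_1$ be obtained from a hyperbolizable manifold $\hat M$ by filling slopes $c_1,\dots,c_r$. Let $\iota:G\to\pi_1(\hat M)$ be a homomorphism whose composition with $\pi_1(\hat M)\to\pi_1(M_1)$ is the marking of $M_1$. Let $\hat\rho_s\in MP(\hat M)$, $s\ge0$, be given by a path in Teichm\"uller space. Suppose that $\hat\rho_s\circ\iota$ is a point $\rho\in AH(M)$ independent of $s$, and that the normalized lengths of the $c_i$ tend to infinity with $s$. Then there is a path $\rho_s$ in $MP(M_1)$ which converges to $\rho$ as $s\to\infty$.
\end{prop}

\begin{proof}
Let $\rho_s\in MP(M_1)$ have the same conformal boundary as $\hat\rho_s$. It depends continuously on $s$. Normalize so that $\hat\rho_s\circ\iota=\rho$ as representations, and fix $o\in\HH$. By Lemma \ref{margulis}, for each $D$ the ball of radius $D$ about $o$ projects into the $\epsilon$-thick part of the quotient of $\hat\rho_s$, with $\epsilon$ independent of $s$. By Theorem \ref{filling}, the filling maps lift to maps of this ball into $\HH$ which are locally bi-Lipschitz with constants tending to $1$. Where defined, these lifts intertwine $\rho$ and $\rho_s$. After conjugating $\rho_s$ they converge to the identity on compact sets. Hence $\rho_s\to\rho$.
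\end{proof}

\begin{lem}\label{cusps}
Every geometrically finite $\rho\in AH(M)$ is the limit of a path in $MP(\Theta(\rho))$.
\end{lem}

\begin{proof}
We follow the construction in \cite{Br}. Normalize a rank-one cusp group of $\rho$ to be generated by $z\mapsto z+1$. For large $C$, the half-planes $\{\pm\im z>C\}$ are precisely invariant under this group. Remove from $N_\rho$ the quotients of the half-spaces over them, and glue the two resulting totally geodesic annuli by $c:z\mapsto z+2iC+s$. Do this at every rank-one cusp.

By Maskit's second combination theorem \cite{Mas}, we obtain geometrically finite structures without rank-one cusps on a manifold $\hat M$. This manifold is $\Theta(\rho)$ with a thickened torus attached along each parabolic annulus, and filling the slopes $c$ gives back $\Theta(\rho)$. The conformal boundary varies by twisting, continuously in $s$, and the restriction of the holonomy to $G$ is always $\rho$. Now apply Proposition \ref{fillpath}.
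\end{proof}

\subsection{Shuffling along a path}

\begin{thm}\label{shufflepath}
If $M_2$ is a shuffle of $M_1$, there is a path in $MP(M_1)$ converging to a point $\rho\in AH(M)$ with $\Theta(\rho)=M_2$.
\end{thm}

\begin{proof}
{\it Step 1: wrapping.} This step is the construction of \cite{AC,ACM}. Write $M_1=X\cup V$, with frontier annuli $A_1,\dots,A_q$ in cyclic order. Drilling out the core of $V$ gives $\hat M=X\cup\hat V$, where
$$
\hat V=S^1\times(\R/q\Z)\times[0,1],\qquad A_j=S^1\times[j-\tfrac14,j+\tfrac14]\times\{1\}.
$$
Let $b$ and $c$ be the classes of the first and second factors. Filling $c$ gives $M_1$. The manifold $\hat M$ is irreducible, and $\pi_1(\hat M)\cong G*_{\la b\ra}\la b,c\ra$. Since $\la b\ra$ is maximal abelian, it is malnormal in $G$. So $\hat M$ is atoroidal, and hence hyperbolizable.

Choose integers $k_j\equiv j\pmod q$ whose order in $\Z$ induces the cyclic order of the $A_j$ in $M_2$. For a long interval $I\subset\R$ we have
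$$M_2=X\cup(S^1\times I\times[0,1]),$$
with $A_j$ attached around the coordinate $k_j$. Reduction modulo $q$ defines an immersion $\iota:M_2\to\hat M$. Its composition with $\hat M\subset M_1$ is a shuffle, which we may take to preserve the markings.

The lift of $\iota$ to universal covers is a map of trees of spaces. It is injective on each vertex space and locally injective on the underlying trees, so it is an embedding. Thus $M_2$ embeds as a compact core in the cover of $\hat M$ corresponding to $\iota_*(G)$. For every $\hat\rho\in MP(\hat M)$, the representation $\rho=\hat\rho\circ\iota_*$ therefore has type $M_2$.

\medskip
{\it Step 2: geodesic annuli.} Put $E_j=S^1\times\{j+\frac12\}\times[0,1]$. Choose $\hat\rho\in MP(\hat M)$ so that the curves $S^1\times\{j+\frac12\}\times\{1\}$ have disjoint annular neighborhoods of large modulus in the conformal boundary. Normalize so that $\hat\rho(b)$ is $z\mapsto z+1$ and $\hat\rho(c)$ is $z\mapsto z+\zeta$. Each neighborhood lifts to an essential annulus of large modulus in $\C/\Z$, and so contains a round annulus. We obtain $q$ horizontal strips in the domain of discontinuity. Each is precisely invariant under $\la b\ra$, and their orbits are disjoint.

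The convex hull of a strip is the vertical slab over it in the upper half-space. Any other translate of one of the strips lies in a complementary half-plane of that strip. So distinct translates of the slabs have disjoint interiors, and the slabs project to disjoint neighborhoods of properly embedded totally geodesic annuli. These annuli run from the chosen curves to the cusp. They are properly homotopic to the $E_j$, because $b$ preserves only one lift of a boundary torus. Homotopic incompressible surfaces are isotopic \cite[Section 5]{Wa}. Applying this to one annulus at a time, we may assume that the slabs project to thin neighborhoods of the $E_j$ in $\hat V$.

\medskip
{\it Step 3: shearing.} For $s\ge0$ define $e:\Z\to\R$ by $e(k_j+mq)=ms$, and put $d_j=e(j+1)-e(j)$. Then $d_{j+q}=d_j$ and $d_1+\dots+d_q=s$. In the $j$th slab, replace the metric by its pull-back under
$$
(x+iy,h)\mapsto(x+d_j\kappa_j(y)+iy,h).
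$$
Here $\kappa_j$ is smooth, is constant near the sides of the strip, and changes from $0$ to $1$ as we cross the strip in the direction of $c$. The result is a complete hyperbolic metric on the interior of $\hat M$. It is bi-Lipschitz to the original one, since the shear is bi-Lipschitz in the Euclidean metric and preserves height. The holonomies $\hat\rho_s\in MP(\hat M)$ are given by a path in Teichm\"uller space.

The holonomy of a loop changes by the insertion of a translation by $\pm d_j$, commuting with the corresponding conjugate of $b$, at each crossing of $E_j$. So the cusp parameter becomes $\zeta+s$, and the normalized length of $c$ tends to infinity. On the other hand, the $\iota$-image of a loop in $M_2$ meets the slabs only while the loop passes through $S^1\times I\times[0,1]$. A passage from $A_j$ to $A_l$ inserts commuting translations whose sum is $e(k_l)-e(k_j)=0$. Hence $\hat\rho_s\circ\iota_*$ is conjugate to $\rho$ for all $s$, and Proposition \ref{fillpath} applies.
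\end{proof}

\subsection{Degenerate ends}

Let $(M',\Pi)$ be a relative compact core of $N_\rho$, with parabolic locus $\Pi$. The components of $\bd M'\sm\Pi$ are its {\it free sides}. The geometrically finite sides carry the components $S_1,\dots,S_p$ of the conformal boundary. The other sides $F_1,\dots,F_r$ carry ending laminations $\lambda_1,\dots,\lambda_r$, defined up to homeomorphisms homotopic to the identity of $M'$. By the ending lamination theorem \cite{BCM,Bo}, the marked pair $(M',\Pi)$ and these data determine $\rho$.

Each $\lambda_j$ is a point of the Gromov boundary of the curve graph of $F_j$. Simple closed curves converge to this point exactly when all their accumulation points in projective measured lamination space are supported on $\lambda_j$ \cite{Kl}. The lamination $\lambda_j$ lies in the Masur domain, and the geodesic representatives in $N_\rho$ of curves converging to it exit the end facing $F_j$; see \cite{Ca1,NS}.

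\begin{thm}[Namazi--Souto \cite{NS}; see also Ohshika \cite{Oh}]\label{ns}
With this notation:
\begin{enumerate}
\item $\rho$ is a limit of geometrically finite representations $\rho_n$ with relative core $(M',\Pi)$, whose conformal structures on the geometrically finite sides of $\rho$ are the $S_i$, and whose shortest curves on each $F_j$ converge to $\lambda_j$.
\item Let $\sigma_n\to\sigma$ in $AH(M)$, where the $\sigma_n$ have relative core $(M',\Pi)$. Suppose that simple closed curves $\beta_n\subset F_j$ converge to $\lambda_j$, and that the translation lengths of $\sigma_n(\beta_n)$ are bounded. Then the homotopy equivalence from $M'$ to a relative core of $N_\sigma$ can be chosen to map $F_j$ homeomorphically onto a free side whose ending lamination is the image of $\lambda_j$.
\end{enumerate}
\end{thm}

The first statement is the form in which the density theorem is proved in \cite{NS}. In the second, continuity of length shows that $\lambda_j$ is not realized in $N_\sigma$, and the conclusion is \cite[Theorem 1.4]{NS}.

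\begin{thm}\label{fibre}
For every marked manifold $M'$, the set $\Theta^{-1}(M')$ is path connected.
\end{thm}

\begin{proof}
The set $MP(M')$ is path connected. By Lemma \ref{cusps}, it suffices to join a geometrically infinite $\rho$ to the representation $\rho_1$ of Theorem \ref{ns}.

Join the conformal structures of $\rho_n$ and $\rho_{n+1}$ on each $F_j$ by a Teichm\"uller geodesic, and keep the $S_i$ fixed. This gives a path $\sigma_t$, $t\ge1$, with relative core $(M',\Pi)$ and with $\sigma_n=\rho_n$. The curve graph is hyperbolic, and the shortest curves along a Teichm\"uller geodesic stay uniformly close to a geodesic in it \cite{MM}. So the shortest curves of $\sigma_t$ on $F_j$ converge to $\lambda_j$ as $t\to\infty$. Their translation lengths are bounded, since a curve of length $\ell$ in the conformal boundary has translation length at most $2\ell e^{\ell/2}$ \cite{Su}.

We claim that $\sigma_t$ has only countably many accumulation points as $t\to\infty$. Let $\sigma=\lim\sigma_{t_n}$ be one. By Theorem \ref{ns}, each $(F_j,\lambda_j)$ appears as a degenerate side of $\sigma$. Different indices give different sides. Otherwise some curves converging to $\lambda_j$ would be homotopic in $M'$ to curves converging to $\lambda_l$, with $l\ne j$, and their geodesic representatives would exit two different ends of $N_\rho$.

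Next, let $\Omega_0$ be the part of the domain of discontinuity of $\sigma_1$ lying over $\bigcup S_i$. There are quasiconformal conjugacies from $\sigma_1$ to $\sigma_{t_n}$ which are conformal on $\Omega_0$. On $\Omega_0$ they omit three loxodromic fixed points with distinct limits, so a subsequence converges to an equivariant holomorphic map. This map is non-constant on each component, since component stabilizers are non-elementary. By Hurwitz's theorem it is injective. It therefore induces a conformal embedding of $\bigcup S_i$ into the conformal boundary of $N_\sigma$. The $S_i$ have finite type, and loops around their punctures are non-trivial in $G$. Hence their images are distinct components of that boundary.

For any point of $AH(M)$, the Euler characteristics of the free sides add up to $2\chi(M)$. So $\sigma$ has no further free sides. By the ending lamination theorem, $\sigma$ is determined by its marked relative core and by the isotopy classes of the homeomorphisms from the $S_i$ and $F_j$ to its free sides. There are countably many choices, which proves the claim.

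Fix a metric on $AH(M)$, and suppose that $\sigma_t$ does not converge to $\rho$. Since $\sigma_n\to\rho$, for every small $\epsilon>0$ the path crosses the sphere of radius $\epsilon$ about $\rho$ at arbitrarily large times. These spheres are compact, so each contains an accumulation point. This contradicts the claim.
\end{proof}

\section{Positions along a path}

\subsection{Components in different chambers}

Let $H$ be a non-abelian factor, let $\rho\in AH(M)$, and put $\Gamma=\rho(H)$. Let $N$ be a compact core of $\HH/\Gamma$; it is unique up to isotopy. Its preimage $Y\subset\HH$ accumulates only on the limit set $\Lambda(\Gamma)$. Thus each component $\Omega'$ of the domain of discontinuity $\Omega(\Gamma)$ lies at infinity in a single component of $\HH\sm Y$. We say that $\Omega'$ lies {\it behind} the plane bounding that component, and that it {\it belongs to} the chamber of this plane.

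\begin{lem}\label{stable}
Let $\Omega',\Omega''$ be components of $\Omega(\Gamma)$ which belong to different chambers, and let $R$ be the subgroup of $H$ preserving both. Then $\rho(R)$ is geometrically finite, and each of its parabolic elements lies in a rank-two abelian subgroup of $\Gamma$.
\end{lem}

\begin{proof}
Component stabilizers are finitely generated by Ahlfors' finiteness theorem, and so is their intersection $R$ \cite{An1}. Suppose that $\rho(R)$ is geometrically infinite. By the covering theorem \cite{Ca2}, it contains a finite index subgroup $J$ of the surface group of a degenerate end of $\HH/\Gamma$. Since $J$ is not quasi-Fuchsian, it has at most one invariant component. This component must contain both $\Omega'$ and $\Omega''$. It is simply connected, and $J$ acts on it as a non-elementary Fuchsian group. Take two elements whose axes cross in this action. An invariant line for the first in $\Omega'$ must meet an invariant line for the second in $\Omega''$, a contradiction.

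Now suppose that a non-trivial $r\in R$ lies in a rank-one cusp group. We may take $N$ to be a relative core. Let $\beta\subset\bd N$ be the core of the corresponding parabolic annulus, and let $P_0$ be the plane containing its $r$-invariant lift. The curve $\beta$ is simple and generates a maximal abelian subgroup. We will show that $\Omega'$ belongs to the chamber of $P_0$. The same then holds for $\Omega''$, which is a contradiction.

Let $\Omega'$ lie behind $P'$. We may assume $P'\ne P_0$. Since $r$ preserves $\Omega'$, it preserves a lift of a free side in $P'$. So there is an essential singular annulus from a multiple of $\beta$ to a curve in a free side, with a lift joining $P_0$ to $P'$. Homotope it into a component $\Sigma_0$ of $\Sigma(N)$. It suffices to show that $\Sigma_0$ contains an essential primitive annulus.

The component $\Sigma_0$ is not a thickened torus. If it is a solid torus, then $\beta$ is isotopic to the core of an annulus of $\Sigma_0\cap\bd N$, so $\Sigma_0$ is primitive and we are done. Otherwise $\Sigma_0$ is an $I$-bundle over a hyperbolic surface. Let $\tau$ be the involution of its horizontal boundary which exchanges the ends of each fiber. The ends of our annulus are homotopic in $\bd N$ to multiples of $\beta$ and $\tau(\beta)$. The second end lay in a free side, so these curves have intersection number zero. In a $\tau$-invariant hyperbolic metric, their geodesic representatives are therefore equal or disjoint. If they were equal, $\beta$ would be a square. So they are disjoint, and the fibers joining them form an essential primitive annulus.
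\end{proof}

\subsection{Limits along a path}

For the rest of this section, $\rho_t$, $t\in[0,1]$, is a path of discrete faithful representations of $G$. We fix non-abelian factors $H,H',H''$ with $H'\ne H\ne H''$, and put
$$
\Gamma=\rho_0(H),\qquad\Lambda'_t=\Lambda(\rho_t(H')),\qquad\Lambda''_t=\Lambda(\rho_t(H'')).
$$
These limit sets are connected, because factors are freely indecomposable. Let $\G\subset\psl$ be the set of all limits of sequences $\rho_{t_n}(h_n)$ with $t_n\to0$ and $h_n\in H$. It is closed and contains $\Gamma$, and $\G\Gamma=\G$.

We need Anderson's intersection theorem \cite{An2}. If $\Gamma_1,\Gamma_2$ are non-elementary tame subgroups of a torsion-free Kleinian group of infinite covolume, then each point of $\Lambda(\Gamma_1)\cap\Lambda(\Gamma_2)$ either lies in $\Lambda(\Gamma_1\cap\Gamma_2)$ or is a parabolic fixed point of both groups. So if the limit sets meet, a non-trivial element of $\Gamma_1$ commutes with a non-trivial element of $\Gamma_2$.

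\begin{lem}\label{disjoint}
For every $\gamma\in\G$, each of $\gamma^{-1}\Lambda'_0$ and $\gamma^{-1}\Lambda''_0$ lies in a component of $\Omega(\Gamma)$.
\end{lem}

\begin{proof}
Let $\gamma=\lim\rho_{t_n}(h_n)$. Pass to a subsequence so that $\rho_{t_n}(G)$ converges geometrically. The limit is a torsion-free Kleinian group containing $\rho_0(G)$ and $\gamma$. It has infinite covolume, since the approximating groups do. If $\Lambda'_0$ met $\gamma\Lambda(\Gamma)$, there would be non-trivial $h\in H$ and $h'\in H'$ such that $\gamma\rho_0(h)\gamma^{-1}$ commutes with $\rho_0(h')$. Then $\rho_{t_n}([h_nhh_n^{-1},h'])\to1$. By Lemma \ref{margulis}, this commutator is trivial for large $n$, which is impossible. The same argument applies to $\Lambda''_0$.
\end{proof}

Take a constant path and $\gamma=1$. We see that for every $\rho\in AH(M)$ the set $\Lambda(\rho(H'))$ lies in a component of $\Omega(\rho(H))$. If we realize $\Theta(\rho)$ as a compact core, $Y_{H'}$ accumulates on this set. Hence {\it $\pos(H,H')$ is the chamber to which this component belongs}.

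Let $Y\subset\HH$ be the preimage of a compact core of $\HH/\Gamma$. Fix a point $o\in\HH$ and a compact set $Q\subset Y$ with $\Gamma Q=Y$. Choose maps $f_t:Y\to\HH$, jointly continuous, such that $f_0$ is the inclusion and
$$f_t\circ\rho_0(h)=\rho_t(h)\circ f_t\qquad(h\in H).$$
They can be constructed over the skeleta of an invariant triangulation.

\begin{lem}\label{lines}
There is a closed ball $Z\subset\HH$ with the following property. For every small $t$ there is a line $\alpha_t$ from a point of $\Lambda''_t$ to a point of $\Lambda'_t$, made of two geodesic rays and a geodesic segment in $Z$, whose rays stay at distance at least $1$ from $f_t(Y)$. Moreover, every sequence $t_n\to0$ has a subsequence along which $\alpha_{t_n}$ converges to a line from $\Lambda''_0$ to $\Lambda'_0$.
\end{lem}

\begin{proof}
Choose $g\in H'$ with $\rho_0(g)$ loxodromic. Let $\ell_t$ be the ray from $o$ to the attracting fixed point of $\rho_t(g)$. There is $D$ such that, for small $t$, the ray $\ell_t$ lies within $D$ of $\rho_t(H')o$ and the set $f_t(Y)$ lies within $D$ of $\rho_t(H)o$. By Lemma \ref{margulis}, there is $m$, independent of $t$, such that at most $m$ elements of $\rho_t(G)$ move $o$ by at most $2D+1$. Since $H\cap H'=1$, a product $h'^{-1}h$ determines $h'\in H'$ and $h\in H$. So at most $m$ points of $\rho_t(H')o$ lie within $D+1$ of $f_t(Y)$.

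Choose $g_0,\dots,g_m\in H'$ such that the rays $\rho_0(g_i)\ell_0$ have distinct endpoints. After initial segments of a fixed length are removed, the rays $\rho_t(g_i)\ell_t$ are more than $2D$ apart for all small $t$. Each lies within $D$ of $\rho_t(H')o$. Hence one of them stays at distance at least $1$ from $f_t(Y)$.

Do the same for $H''$, and join the initial points of the two rays. The last assertion holds because the rays come from finitely many continuous families.
\end{proof}

The next proposition is where a path behaves differently from a sequence.

\begin{prop}\label{key}
Let $\gamma=\lim\rho_{t_n}(h_n)$, where $t_n\to0$ and $h_n$ leaves every finite subset of $H$. Then the components of $\Omega(\Gamma)$ containing $\gamma^{-1}\Lambda'_0$ and $\gamma^{-1}\Lambda''_0$ belong to the same chamber.
\end{prop}

\begin{proof}
For components $\Omega_1,\Omega_2$ of $\Omega(\Gamma)$, put
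$$
O(\Omega_1,\Omega_2)=\{\eta\in\psl:\eta^{-1}\Lambda'_0\subset\Omega_1,\ \eta^{-1}\Lambda''_0\subset\Omega_2\}.
$$
These sets are open and disjoint, and they cover $\G$ by Lemma \ref{disjoint}. Let $\gamma\in O=O(\Omega',\Omega'')$, and suppose that $\Omega'$ and $\Omega''$ belong to different chambers. Let $R\subset H$ be their common stabilizer. The set $\Xi=\G\cap O$ is closed, and is invariant under right multiplication by $\rho_0(R)$.

\medskip
{\it Step 1: there is a compact set $\Delta\subset\Xi$ with $\Xi=\Delta\rho_0(R)$.} Let $\eta=\lim\rho_{s_n}(u_n)\in\Xi$, and let $\alpha$ be a subsequential limit of the lines $\alpha_{s_n}$. Each point of $\eta Y$ is a limit of points of $f_{s_n}(Y)$, so the two rays of $\alpha$ miss $\eta Y$. The ends of $\eta^{-1}\alpha$ lie behind different planes, so $\alpha$ meets $\eta Y$. Hence $\eta Y$ meets $Z$. Thus for some $u\in H$, the element $\eta\rho_0(u)$ lies in the compact set
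$$\G_0=\{\xi\in\G:\xi Q\cap Z\ne\emptyset\}.$$
It also lies in $O(u^{-1}\Omega',u^{-1}\Omega'')$. Since $\G_0$ meets only finitely many of the sets $O(\Omega_1,\Omega_2)$, the element $u$ lies in one of finitely many cosets $Rw_1,\dots,Rw_l$, independent of $\eta$. We take $\Delta=\Xi\cap\bigcup_i\G_0\rho_0(w_i)^{-1}$.

\medskip
{\it Step 2.} Choose an open set $U\supset\Delta$ with compact closure $\overline U\subset O$. We claim that for some $\delta>0$ the following hold.
\begin{enumerate}
\item[(a)] If $t\le\delta$, $h\in H$ and $\rho_t(h)\in\overline U$, then $\rho_t(hr)\in U$ for some $r\in R$.
\item[(b)] For each compact $C\subset\psl$, only finitely many $r\in R$ satisfy $\rho_t(r)\in C$ for some $t\le\delta$.
\end{enumerate}
If (a) failed for every $\delta$, a sequence of counterexamples $\rho_{s_n}(u_n)$ would converge to some $\eta\in\G\cap\overline U\subset\Xi$. By Step 1, $\eta\rho_0(r)\in U$ for some $r\in R$. Then $\rho_{s_n}(u_nr)\in U$ for large $n$, a contradiction.

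For (b), Lemma \ref{stable} shows that $\rho_0(R)$ is geometrically finite and that its parabolic elements stay parabolic under every $\rho_t$. If $R$ is abelian, (b) is immediate. Otherwise Marden's stability theorem \cite{Mar} gives, for small $t$, a $2$-quasiconformal map conjugating $\rho_0|R$ to $\rho_t|R$. These maps move three given loxodromic fixed points only slightly, so they lie in a compact family. Now (b) follows from the discreteness of $\rho_0(R)$.

\medskip
{\it Step 3.} For $h\in H$, consider the set
$$I(h)=\{t\in[0,\delta]:\rho_t(hr)\in U\text{ for some }r\in R\}.$$
It is open in $[0,\delta]$. If $t$ lies in its closure, (b) gives $r\in R$ with $\rho_t(hr)\in\overline U$, and then $t\in I(h)$ by (a). So $I(h)$ is either empty or all of $[0,\delta]$.

Since $\gamma\in\Delta\rho_0(R)$, we have $t_n\in I(h_n)$ for large $n$. Therefore $0\in I(h_n)$, that is, $\rho_0(h_nr_n)\in U$ for some $r_n\in R$. The elements $h_nr_n$ then lie in a finite set. As $\rho_{t_n}(h_n)$ is bounded, so is $\rho_{t_n}(r_n)$. By (b) the $r_n$ lie in a finite set, and hence so do the $h_n$. This is a contradiction.
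\end{proof}

\subsection{Counting intersections}

By Theorem \ref{acm}, and since the orientation of a lattice is constant along a path, all the manifolds $\Theta(\rho_t)$ have equivalent pieces. So the positions $\pos_t(H,H')$ of $\Theta(\rho_t)$ lie in a single set of chambers $\K$.

\begin{thm}\label{constant}
The position $\pos_t(H,H')$ does not depend on $t$.
\end{thm}

\begin{proof}
We first show that
$$\Phi(t)=\pos_t(H,H')-\pos_t(H,H'')\in\Z[\K]$$
is locally constant. After reparametrizing, it suffices to show that every sequence $t_n\to0$ has a subsequence with $\Phi(t_n)=\Phi(0)$. We write $\rho_n,f_n,\alpha_n$ for $\rho_{t_n},f_{t_n},\alpha_{t_n}$, and assume that $\alpha_n\to\alpha$ as in Lemma \ref{lines}.

Let $f:Y\to\HH$ be a map, and let $\omega$ be a proper oriented line with $f^{-1}(\omega)$ compact. Pull back the class in $H^2(\HH,\HH\sm\omega)$ dual to $\omega$ to $H^2_c(Y)$, and apply $\bd_N$. Call the result $\la f,\omega\ra\in\Z[\K]$. Its coefficient at $K$ is the algebraic number of crossings of $\omega$ with the images of the planes of $K$. It is unchanged by homotopies during which $f^{-1}(\omega)$ stays in a compact set, and it is a sum of local contributions from $f^{-1}(\omega)$. If both ends of $\omega$ lie in $\Omega(\Gamma)$, then $\la f_0,\omega\ra$ is the chamber of its terminal point minus the chamber of its initial point. In particular $\la f_0,\alpha\ra=\Phi(0)$.

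We compute $\la f_n,\alpha_n\ra$ in two ways. Let $Y_n\subset\HH$ be the preimage of a compact core of $\HH/\rho_n(H)$. The straight-line homotopy takes $f_n$ to the lift $Y\to Y_n$ of a primitive shuffle. It stays in a bounded neighborhood of $Y_n$. The line $\alpha_n$ meets this neighborhood in a bounded set, since its ends lie in $\Omega(\rho_n(H))$. By Lemma \ref{chambers},
\begin{equation}\label{global}
\la f_n,\alpha_n\ra=\Phi(t_n).
\end{equation}

For the second computation, consider the elements $h\in H$ such that $\rho_n(h)f_n(Q)$ meets $\alpha_n$. The intersection lies in $Z$, so these $\rho_n(h)$ lie in a fixed compact set. By Lemma \ref{margulis} their number is bounded. After passing to a subsequence, they therefore lie in
$$h_{0,n}E\cup h_{1,n}E\cup\dots\cup h_{l,n}E,$$
where $E\subset H$ is a fixed finite set, $h_{0,n}=1$, the sequence $h_{i,n}^{-1}h_{j,n}$ leaves every finite set for $i\ne j$, and $\rho_n(h_{j,n})$ converges to some $\gamma_j\in\G$.

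Choose a compact set $C\subset Y$ whose interior in $Y$ contains $\rho_0(E)Q$ and all the compact sets $Y\cap\gamma_j^{-1}\alpha$. For large $n$ the sets $\rho_0(h_{j,n})C$ are disjoint, and they cover $f_n^{-1}(\alpha_n)$. By equivariance, the contribution of the $j$th set is $h_{j,n}$ applied to the contribution of $C$ to $\la f_n,\rho_n(h_{j,n})^{-1}\alpha_n\ra$. Now $f_n\to f_0$ uniformly on $C$, and the lines $\rho_n(h_{j,n})^{-1}\alpha_n$ converge to $\gamma_j^{-1}\alpha$, which misses the frontier of $C$ in $Y$. So for large $n$,
\begin{equation}\label{local}
\la f_n,\alpha_n\ra=\sum_{j=0}^l h_{j,n}\la f_0,\gamma_j^{-1}\alpha\ra.
\end{equation}
The term with $j=0$ is $\Phi(0)$. The other terms vanish by Proposition \ref{key}. Thus (\ref{global}) and (\ref{local}) give $\Phi(t_n)=\Phi(0)$, and $\Phi$ is constant on $[0,1]$.

Now take $H''=hH'h^{-1}$ with $h\in H$, and put $K_t=\pos_t(H,H')$. By (\ref{equiv}), the element $K_t-hK_t$ is independent of $t$. If it is non-zero for some $h$, it determines $K_t$. Otherwise every $K_t$ is fixed by $H$, and $K_t$ is constant by Lemma \ref{invariant}.
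\end{proof}

\section{Main results}

\subsection{Path components}

The following statement contains Theorem \ref{main}.

\begin{thm}\label{full}
For $\rho,\rho'\in AH(M)$, the following are equivalent:
\begin{enumerate}
\item $\rho$ and $\rho'$ are joined by a path in $AH(M)$.
\item $\Theta(\rho)$ and $\Theta(\rho')$ have equivalent pieces and the same positions.
\item $\Theta(\rho)$ and $\Theta(\rho')$ are related by a finite sequence of shuffles.
\end{enumerate}
\end{thm}

\begin{proof}
The first condition implies the second by Theorem \ref{constant} and the remark preceding it. The second implies the third by Proposition \ref{complete}. By Theorem \ref{fibre} each fiber of $\Theta$ is path connected, and by Theorem \ref{shufflepath} two fibers related by a shuffle are joined by a path. So the third condition implies the first.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If $\bd M$ is incompressible, Theorem \ref{acm} shows that the types occurring in one component of $AH(M)$ differ by primitive shuffles. So that component is path connected.

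In the second case every piece is an $I$-bundle over a closed surface. Its marked type is determined by its fundamental group. The base contains a two-sided non-separating simple closed curve, and the vertical annulus over this curve is primitive. So each piece has only one chamber, and condition 2 of Theorem \ref{full} always holds.
\end{proof}

\subsection{Failure of path connectivity}

\begin{proof}[Proof of Theorem \ref{example}]
Let $B$ be the projective plane with two open disks removed, and let $\Sigma_0$ be the orientable $I$-bundle over $B$. Form $N$ by gluing a solid torus to each of the two annuli over $\bd B$, so that the annulus winds three times around the solid torus. This is a book of $I$-bundles. It is hyperbolizable with incompressible boundary, and $\Sigma(N)$ consists of copies of $\Sigma_0$ and of the two solid tori; see \cite{CM} for such manifolds. Its fundamental group is $H=\la u,v,w:u^3v^3w^2=1\ra$.

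An essential two-sided simple closed curve in $B$ is either parallel to the boundary or bounds a M\"obius band. So the core of every essential embedded annulus in $N$ is a cube or a square. Hence {\it every chamber of $N$ is a single plane}.

A lift of $\Sigma_0$ meets two distinct planes $P$ and $P'$. Both are preserved by the fundamental group of the horizontal boundary of $\Sigma_0$, which is a four-holed sphere. The involution $\tau$ exchanging the ends of the fibers reverses the orientation of this surface, so it preserves at most two isotopy classes of non-peripheral simple closed curves. Let $\beta$ be a non-peripheral simple closed curve in another class, and let $b\in H$ generate the stabilizer of a lift of $\beta$ in $P$ lying on our lift of $\Sigma_0$. Then $bP'=P'$. The centralizer of $b$ lies in $\pi_1(\Sigma_0)$, and a proper root of $b$ there would force $\tau(\beta)$ to be isotopic to $\beta$. So $\la b\ra$ is maximal abelian.

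Let $M$ be the boundary connected sum of $N$ and a solid torus, along a disk disjoint from $\beta$. Write $G=H*\la g\ra$, where the lift of the solid torus preserved by $g$ is attached to $P'$. For $h\in H$, let $\chi_h$ be the automorphism of $G$ which is the identity on $H$ and sends $g$ to $hgh^{-1}$. If $hP'=P'$, then $\chi_h$ is induced by the homeomorphism of $M$ which slides the disk around a loop in $\bd N$. In that case precomposition with $\chi_h$ preserves $MP(M)$.

Attach a thickened torus to $M$ along an annular neighborhood of $\beta$. As in the proof of Theorem \ref{shufflepath}, the result $\hat M$ is hyperbolizable, with $\pi_1(\hat M)=G*_{\la b\ra}\la b,c\ra$. Fix $\hat\rho\in MP(\hat M)$. Filling the slope $cb^{-n}$ gives back $M$, and induces the homomorphism $q_n:\pi_1(\hat M)\to G$ which is the identity on $G$ and sends $c$ to $b^n$. By Theorem \ref{filling}, applied as in Proposition \ref{fillpath}, there are $\sigma_n\in MP(M)$ with $\sigma_n\circ q_n\to\hat\rho$.

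Define $\iota:G\to\pi_1(\hat M)$ to be the identity on $H$, with $\iota(g)=cgc^{-1}$. Then $q_n\circ\iota=\chi_{b^n}$, so
$$
\sigma_n\circ\chi_{b^n}\longrightarrow\rho:=\hat\rho\circ\iota.
$$
Since $bP'=P'$, the representation $\rho$ lies in the closure of $MP(M)$.

The piece of $\Theta(\rho)$ is $N$, because $N$ is embedded in $\hat M$. In the universal cover of $\hat M$, the reduced path from $Y_H$ to $cgc^{-1}Y_H$ leaves $Y_H$ through the $b$-invariant lift of $\beta$ in $P$. So the limit set of $\rho(gHg^{-1})$ lies behind $P$, and $\pos(H,gHg^{-1})=\{P\}$ for $\rho$.

For each $h$ in the stabilizer of $P'$, the point $\rho\circ\chi_h$ also lies in the closure of $MP(M)$, and it has $\pos(H,gHg^{-1})=\{hP\}$. There are infinitely many planes $hP$. Otherwise a closed surface subgroup would preserve both $P$ and $P'$, and $N$ would be an $I$-bundle over a closed surface. By Theorem \ref{constant}, the points $\rho\circ\chi_h$ lie in infinitely many path components of $AH(M)$. The closure of $MP(M)$ is connected, so they all lie in one connected component.
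\end{proof}

\end{document}
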